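\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bT}{\bar{\mathcal T}}
\newcommand{\tT}{\tilde{\mathcal T}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\te}{\mathfrak e}
\newcommand{\mm}{\mathbf m}
\newcommand{\lip}{\mathbf l}
\newcommand{\la}{\lambda}
\newcommand{\bg}{\bar g}

\title[Memory Renormalises the Navier-Stokes Nonlinearity]{Memory Renormalises the Nonlinearity: Large-Scale Dynamics of the 3D Navier-Stokes Equations Stirred by Fractional and Coloured Noise}
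\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the three-dimensional Navier-Stokes equations stirred at small scales by an isotropic Gaussian force with memory, for instance a fractional noise with Hurst parameter $H\in(\frac14,\frac34)$. We add no friction, postulate no splitting of the velocity, and do not truncate the nonlinearity. When the force is spread over many octaves, each at small Reynolds number, the velocity converges in probability to the solution of $\partial_tu+\gamma_*u\cdot\nabla u+\nabla p=\nu_*\Delta u$, as long as the latter is smooth. The pair $(\nu_*,\gamma_*)$ is given by an explicit differential equation. Persistent noise gives $\gamma_*>1$, antipersistent noise gives $\gamma_*<1$, and white noise is the only force for which $\gamma_*$ is identically one. We determine all attainable pairs. In the inviscid limit, the large scales follow the Euler flow at a speed which can be any positive multiple of the usual one.
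\end{abstract}
\maketitle

\section{Introduction}
Stochastic models of large-scale fluid motion are often derived from a fast-slow system such as
\begin{equation}\label{fs}
\begin{cases}
du=\big(\nu\Delta u-(u+v)\cdot\nabla u-\nabla p\big)dt,\\
dv=\big(\nu\Delta v-\epsilon^{-1}v-(u+v)\cdot\nabla v-\nabla p'\big)dt+\epsilon^{-\vartheta}dW,
\end{cases}
\end{equation}
with $u,v$ divergence free. If $W$ is Brownian and $\vartheta=1$, the limit $\epsilon\to0$ produces transport noise and an It\^o-Stokes drift \cite{FP,DP,DH1}. Turbulent fluctuations are correlated in time, and this led Luongo and Triggiano \cite{LT} to take for $W$ a fractional Brownian motion with $H>\frac13$. Depending on $H$ and $\vartheta$, they obtain along subsequences either fractional transport noise or the drift. Li and Sobczak \cite{LS} treat the case of a linear fast equation.

System \eqref{fs} rests on two modelling assumptions. The friction $\epsilon^{-1}v$ is absent from the Navier-Stokes equations. Moreover, the splitting is postulated rather than derived, as is pointed out in \cite[Appendix A]{LT}. It places the action $u\cdot\nabla v$ of the large scales in the fast equation, where the friction suppresses it. The underlying question is what memory in the small-scale forcing does to the large scales of the Navier-Stokes equations themselves,
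\begin{equation}\label{NS}
\partial_tU+U\cdot\nabla U+\nabla p=\nu\Delta U+F,\qquad\nabla\cdot U=0,\qquad U(0)=u_0,
\end{equation}
on $\mathbb T^3=(\R/2\pi\mathbb Z)^3$. We answer it for the isotropic Gaussian forces
\begin{equation}\label{force}
F(t,x)=\sum_{k\in\mathbb Z^3\setminus\{0\}}\Pi(k)e^{ik\cdot x}\int_\R e^{i\tau t}\sqrt{a(k)\,|k|\,f(\tau/|k|^2)}\;\xi_k(d\tau).
\end{equation}
Here $\Pi(k)=\mathrm{Id}-\hat k\otimes\hat k$ and $\hat k=k/|k|$. The $\xi_k$ are $\mathbb C^3$-valued white noises with covariance $\mathrm{Id}\,d\tau$, independent up to the constraint that $F$ is real. The \emph{amplitude} $a\ge0$ has finite support and is constant on each shell $2^{i-1}<|k|\le2^i$. The factor $|k|$ makes the force scaling critical: $a(k)$ is proportional to the squared Reynolds number at frequency $|k|$. The memory is encoded in an even measurable function $f$, not almost everywhere zero, with
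\begin{equation}\label{hpf}
0\le f(s)\le C\,(|s|^b+|s|^{-b})\qquad\text{for some }b\in[0,\tfrac12).
\end{equation}
Constant $f$ gives white noise. The choice $f_H(s)=\frac1{2\pi}\Gamma(2H+1)\sin(\pi H)|s|^{1-2H}$, with $H\in(\frac14,\frac34)$, gives the time derivative of a fractional Wiener process.

Boussinesq's hypothesis suggests that such a force only increases the viscosity felt by the large scales. We prove that memory also changes the coefficient of the nonlinear term.

\subsection{Methodologies and Main Results}
Consider the system
\begin{equation}\label{ode}
\dot\nu=\gamma^2\,\mathsf A(\nu),\qquad\dot\gamma=\gamma^3\,\mathsf B(\nu),
\end{equation}
where
\[
\mathsf A(\nu)=\frac8{15}\int_\R\frac{\nu^3f(s)}{(\nu^2+s^2)^3}\,ds,\qquad
\mathsf B(\nu)=\frac2{15}\int_\R\frac{(\nu^2-3s^2)f(s)}{(\nu^2+s^2)^3}\,ds.
\]
Its solution with initial value $(\nu,1)$ is global, see Section \ref{sec:limit}. We denote its value at time $\Sigma$ by $(\nu_*,\gamma_*)$.

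\begin{theorem}\label{main}
Let $f$ satisfy \eqref{hpf} and let $\nu,\Sigma_0>0$. There is $\eta>0$ with the following property. Let $a^N$ be amplitudes such that, as $N\to\infty$,
\begin{equation}\label{hpa}
a^N(k)\le\frac\eta{\log(2+|k|)},\qquad\max_ka^N(k)\to0,\qquad\sum_k\frac{a^N(k)}{|k|^3}\to\Sigma\le\Sigma_0.
\end{equation}
Let $u$ be a smooth solution on $[0,T]\times\mathbb T^3$ of
\begin{equation}\label{limit}
\partial_tu+\gamma_*\,u\cdot\nabla u+\nabla p=\nu_*\Delta u,\qquad\nabla\cdot u=0,\qquad u(0)=u_0.
\end{equation}
Then, with probability tending to one, \eqref{NS} with amplitude $a^N$ has a unique continuous mild solution $U^N$ on $[0,T]$, and it is smooth in space. For every $s>1$, $U^N\to u$ in probability in $C([0,T];H^{-s})$.
\end{theorem}

\begin{remark}
Condition \eqref{hpa} covers the weak coupling scaling $a^N=\hat a\,\mathbf 1_{|k|\le2^N}/N$ for small $\hat a$. It also allows every value of $\Sigma$. Take $a^N=\epsilon_N/i$ on the shells $N\le i\le N'$, with $\epsilon_N\to0$ and $N'$ suitably large. In this case only frequencies above $2^{N-1}$ are forced.
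\end{remark}

\begin{theorem}\label{memory}
Fix $\nu>0$.
\begin{enumerate}
\item[(i)] For fractional noise, $f=f_H$, set $P=2H^2+2H+3$. Then
\[
\frac{\nu_*}\nu=\Big(1+\frac{2HP\,\Gamma(2H+1)}{15\,\nu^{2+2H}}\,\Sigma\Big)^{\frac{1+H}{P}},\qquad
\gamma_*=\Big(\frac{\nu_*}\nu\Big)^{\frac{2H-1}{2(1+H)}}.
\]
\item[(ii)] If $f$ is constant almost everywhere, then $\gamma_*=1$. For every other $f$, $\gamma_*\neq1$ except for a discrete set of values of $\Sigma$.
\item[(iii)] As $f$ and $\Sigma>0$ vary, $(\nu_*,\gamma_*)$ ranges exactly over the set
\[
\nu_*>\nu,\qquad0<\gamma_*<(\nu_*/\nu)^{1/4}.
\]
\end{enumerate}
\end{theorem}

Thus the large scales are advected by an additional drift $(\gamma_*-1)u$, which depends on the solution. By (iii), an isotropic force can almost switch off the nonlinearity while almost preserving the viscosity. The effect survives as $\nu\to0$.

\begin{corollary}\label{euler}
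Let $\gamma\ne1$ be positive and let $H\in(\frac14,\frac34)$ satisfy $(H-\frac12)(\gamma-1)>0$. For each $\nu>0$ there are amplitudes $a^{\nu,N}$, supported in $|k|\ge N$, with the following property. If $u^E$ is a smooth Euler flow on $[0,\gamma T]$, $u_0=u^E(0)$ and $f=f_H$, then
\[
\lim_{\nu\to0}\lim_{N\to\infty}U^{\nu,N}(t)=u^E(\gamma t)\qquad\text{in }C([0,T];H^{-s}),\ s>1,
\]
the inner limit being in probability.
\end{corollary}

The mechanism is a Doppler effect. A uniform flow $u$ shifts the frequency at which the mode $k$ is forced by $u\cdot k$. Unless the spectrum is flat, this changes the energy of the mode and creates a Reynolds stress proportional to $u\otimes u$.

No finite perturbative expansion is available at critical scaling. We instead eliminate frequencies one band at a time, and obtain an exact equation for the remaining field $\phi$, with a random nonlinear stress $\cT_n(\phi)$. Its fluctuations are controlled by Gaussian concentration, because its Lipschitz constant with respect to the noise contracts at each step. By symmetry, its mean has only two components which do not contract, and they follow \eqref{ode}.

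\begin{remark}
We do not treat a fixed Reynolds number per octave, the ranges $H\le\frac14$ and $H\ge\frac34$, or times beyond the smooth lifespan of $u$. Nor do we address the two scalings of \eqref{fs} left open in \cite{LT}.
\end{remark}

We close with the related literature. For white noise, \eqref{ode} reduces to the one-loop law of Forster, Nelson and Stephen \cite{FNS} and Yakhot and Orszag \cite{YO}. That temporal correlations renormalise the nonlinearity was predicted for the Burgers equation in \cite{MHKZ}. Formal two-scale expansions for periodic flows that are not Galilean invariant appear in \cite{FSS,DF,GVF}. To our knowledge, no such renormalisation has been proved for \eqref{NS} with noise having memory.

Effective viscosities were derived in \cite{CGT,KRYZ} for truncated Markovian equations with an explicit Gaussian invariant measure. The recent works \cite{DH2,DHM} prescribe the advecting field, and \cite{DH2} stays below critical scaling. A linear critical equation at weak coupling is treated by high-order expansions in \cite{GR,DS}.

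Our elimination scheme follows the renormalisation group approach to subcritical equations of Kupiainen \cite{Ku}, see also \cite{Du}. The idea that a derivative with respect to the noise scales better than the object itself comes from \cite{LOTT}. Building up a diffusivity over many scales is in the spirit of \cite{AV}.

\subsubsection*{Plan of the paper}
Section \ref{sec:prel} introduces the norms. Section \ref{sec:noise} decomposes the noise and computes the Reynolds stress of one band. Section \ref{sec:step} defines the effective stress, and Section \ref{sec:apriori} estimates its fluctuations and its mean. The main results are proved in Section \ref{sec:limit}.

\section{Preliminaries}\label{sec:prel}
\subsection{Notation}
We write $u\odot v$ for the traceless part of $\frac12(u\otimes v+v\otimes u)$ and $\cS\phi$ for the traceless part of $\nabla\phi+\nabla\phi^T$. We set $\cD=-\Pi\operatorname{div}$. A \emph{stress} is a continuous field of symmetric traceless matrices on $[0,T]\times\mathbb T^3$. Fields may be complex. Fix
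\[
\beta=0.55,\quad\beta'=0.6,\quad\kappa=0.05,\quad q=1000,\quad\max\{0.7,\tfrac{1+b}2\}\le\alpha<\tfrac34,\quad r=\tfrac1{1-\alpha}.
\]

We choose, in this order, a large power of two $L$ and small numbers $\delta$, $\rho$, $\eta$. None of them depends on $u_0$ or $T$. Constants $C_0$ are independent of all four. Constants $C$ may depend on $L,f,\nu,\Sigma_0$. Constants $c$ and those implicit in $\lesssim$ and $O(\cdot)$ may also depend on $\delta$ and $\rho$. Any further dependence is shown by a subscript.

Set $\la_n=L^n$. Let $\chi_n=\chi(D/\la_n)$, where $0\le\chi\le1$ is smooth and radial, equals one on the unit ball, and vanishes outside the ball of radius two. Let $P_n=\chi(D/2\la_n)$. We fix $n_*\ge2$ with $\la_{n_*}^2T\ge1$. Norms are used only at levels $n\ge n_*$.

\subsection{Small Scales Assumptions}
Dividing $U$ by $\rho$ puts a coefficient $\rho$ in front of the nonlinearity and divides $a$ by $\rho^2$. System \eqref{ode} is invariant under $(\gamma,\Sigma)\mapsto(\rho\gamma,\Sigma/\rho^2)$. We work with the rescaled equation without changing notation, and we omit the index $N$.

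The \emph{band} $j\ge0$ is the set $\la_{j-1}<|k|\le\la_j$. Put
\[
g_j^2=\sum_{k\in\text{band }j}\frac{a(k)}{|k|^3},\qquad g=\max_jg_j,\qquad\bg_n^2=2^{-n}g^2+\sum_j2^{-|n-j|}g_j^2.
\]
We may assume $g>0$. On band $j$ we have $a\lesssim g_j^2$. By \eqref{hpa},
\begin{equation}\label{gbar}
g\to0,\qquad\bg_{n\pm1}^2\le2\bg_n^2,\qquad\sum_n\bg_n^2\lesssim1,\qquad\bg_n^2\lesssim\min\{g^2,\eta/(n+1)\}.
\end{equation}
Let $c_n=(\nu_n,\gamma_n)$ be the solution of \eqref{ode} started from $(\nu,\rho)$, at time $\sum_{j>n}g_j^2$. The $\nu_n$ stay in a fixed compact subset of $(0,\infty)$, and $\gamma_n\le C\rho$. Set $\hat\nu_n=\nu_{n-1}-\nu_n$ and $\hat\gamma_n=\gamma_{n-1}-\gamma_n$. Both are $O(g_n^2)$.

\subsection{Norms and change of scale}
For $z=(t,x)$, let $Q_n(z)$ be the set of points with $|t'-t|\le\la_n^{-2}$ and $|x'-x|\le\la_n^{-1}$. Let $d_n(z,z')=1+\la_n^2|t-t'|+\la_n|x-x'|$. For a vector field put
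\[
|\phi|_{n,z}=\sup_{Q_n(z)}\big(\la_n^{-1}|\phi|+\la_n^{-3}|\nabla^2\phi|\big)+\la_n^{-1-2\beta}[\phi]_{\beta,Q_n(z)},
\]
where $[\cdot]_\beta$ is the H\"older seminorm in time, uniformly in space. Put also
\[
|\phi|_{n,z,w}=\sup_{z'}d_n(z,z')^{-w}|\phi|_{n,z'},\qquad|\phi|_n=\sup_z|\phi|_{n,z},\qquad B_n=\{|\phi|_n<1\}.
\]
Then $|\phi|_{n,z}\le L^{-1}|\phi|_{n-1,z}$, so $2B_{n-1}\subset\frac12B_n$.

A \emph{test} at level $n$ is a pair $\te=(I,x)$, where $I\subset[0,T]$ is an interval with $0<|I|\le\la_n^{-2}$. It is located at $(\sup I,x)$. It acts on a stress by
\[
\sigma[\te]_n=\frac1{\omega_n(|I|)}\int_IP_n\sigma(t,x)\,dt,\qquad\omega_n(\ell)=(\la_n^2\ell)^\alpha+\la_n^{-2}\ell^{\beta'}.
\]
Note that $|\sigma[\te]_n|\le C_0\la_n^{-2}\sup_zd_n(\te,z)^{-20}|\sigma(z)|$.

We also need a norm which is summable over cells. Let $t_i=i\la_n^{-2}\wedge T$, for $0\le i\le\lceil\la_n^2T\rceil$. For a stress, let $\sigma^*(i,x)$ be the supremum of $|\sigma[(I,x)]_n|$ over tests with $I\subset[t_{i-1},t_{i+1}]$. For a vector field, let $\phi^*(i,x)=|\phi|_{n,(t_i,x)}$. In both cases define
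\[
\|\sigma\|_{Z_n}^2=\la_n^3\int_{\mathbb T^3}\Big(\sum_i\sigma^*(i,x)^r\Big)^{2/r}dx.
\]

A \emph{functional} is a holomorphic map $R$ from a ball of vector fields to stresses. Define
\begin{gather*}
\|R\|_{n,\te,w}=\sup_{\phi\in B_n}\Big(|R(\phi)[\te]_n|+\sup_{|h|_{n,\te,w}\le1}|DR(\phi)h\,[\te]_n|\Big),\\
\|R\|_{n,w}=\sup_\te\|R\|_{n,\te,w},\qquad[R]_n=\sup_\te\sup_{\phi\in2B_n}|R(\phi)[\te]_n|.
\end{gather*}
For a random functional $R$ and a random field $X$, set
\[
\mm^p_{n,w}(R)=\sup_\te\big\|\,\|R\|_{n,\te,w}\big\|_{L^p(\Omega)},\qquad\mm^p_n(X)=\sup_z\big\|\,|X|_{n,z}\big\|_{L^p(\Omega)}.
\]
A prime on a norm means that $B_n$ is replaced by $\frac12B_n$. For an event $G$, let $\lip_n(R;G)$ be the least constant such that
\[
\|R^{\xi+h}(\phi)-R^\xi(\phi)\|_{Z_n}\le\lip_n(R;G)\,\|h\|_{L^2}
\]
for all $\phi\in2B_n$ and all Cameron-Martin shifts $h$ with $\xi,\xi+h\in G$. The same notation is used for fields, and $G$ is omitted when $G=\Omega$.

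\begin{lemma}\label{scale}
Let $n'<n$, $\Lambda=\la_n/\la_{n'}$, and let $\te=(I,x)$ be a test at level $n'$. There is a positive measure $\pi$ on tests at level $n$ such that $\int d_{n'}(\te,\te')^{400}\pi(d\te')\le C_0$ and
\[
|\sigma[\te]_{n'}|\le\Lambda^2\int|\sigma[\te']_n|\,\pi(d\te').
\]
If $n'=n-1$ and $|I|\le\la_n^{-40}$, the factor $\Lambda^2$ may be replaced by $L^{-2}$. Moreover,
\begin{equation}\label{Zcontr}
\|\sigma\|_{Z_{n-1}}\le C_0L^{2\alpha-3/2}\|\sigma\|_{Z_n},\qquad\sup_\te|\sigma[\te]_n|\le C_0\|\sigma\|_{Z_n}.
\end{equation}
\end{lemma}
\begin{proof}
Use $P_{n'}=P_{n'}P_n$ and the rapid decay of the kernel of $P_{n'}$. If $|I|\le\la_n^{-2}$, then $\omega_n(|I|)\le\Lambda^{2\alpha}\omega_{n'}(|I|)$. If $|I|\le\la_n^{-40}$, the second term of $\omega_n$ dominates, so $\omega_n(|I|)\le2L^{-2}\omega_{n-1}(|I|)$. A longer interval is cut into at most $2\la_n^2|I|$ intervals of length at most $\la_n^{-2}$. This gives $\pi$.

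For \eqref{Zcontr}, apply H\"older's inequality to the sum over these intervals, using $1-\frac1r=\alpha$. Then $\sigma^*$ at level $n-1$ is at most $C_0L^{2\alpha}$ times a spatial average of the $\ell^r$ norm of $\sigma^*$ at level $n$ over nearby times. Minkowski's inequality and the normalisation of $dx$ give the first bound. The second is Bernstein's inequality.
\end{proof}

In particular, each norm of a functional at level $n-1$ is at most $C$ times the corresponding primed norm at level $n$. The next lemma improves this bound, up to finitely many evaluations.

\begin{lemma}\label{net}
Let $3\le w\le9$, let $\te$ be a test at level $n-1$, and put
\[
\mathfrak a=\int\|R\|'_{n,\te',w}\,d_{n-1}(\te,\te')^{400}\pi(d\te').
\]
There is a set $\mathcal N\subset2B_{n-1}$ with at most $C$ elements such that
\[
\|R\|_{n-1,\te,w}\le C_0L^{-\kappa}\mathfrak a+C\max_{\phi\in\mathcal N}|R(\phi)[\te]_{n-1}|.
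\]
The set $\mathcal N$ does not depend on $R$, and one set serves all tests located in a given cell $Q_{n-1}(z)$.
\end{lemma}
\begin{proof}
Write $\Psi(\phi)=R(\phi)[\te]_{n-1}$ and $d=d_{n-1}(\te,\cdot)$. By Lemma \ref{scale},
\[
|D\Psi(\phi)h|\le L^2\mathfrak a\,\sup_zd(z)^{-w}|h|_{n,z}.
\]
By Arzel\`a-Ascoli we can choose $\mathcal N$ so that each $\phi\in2B_{n-1}$ has some $\phi'\in\mathcal N$ with $|\phi-\phi'|\le L^{-2}\la_{n-1}$ on $\{d\le2L\}$. The other two terms of $|\phi-\phi'|_{n,z}$ are small by scaling alone. Hence $|\phi-\phi'|_{n,z}\le C_0L^{-1-2\beta}d(z)^w$ for all $z$. Since $1-2\beta=-2\kappa$,
\[
\sup_{2B_{n-1}}|\Psi|\le\max_{\mathcal N}|\Psi|+C_0L^{-2\kappa}\mathfrak a.
\]

Now let $\phi\in B_{n-1}$ and $|h|_{n-1,\te,w}\le1$. Split $h=h_1+h_2$ by a smooth cutoff, with $h_1$ supported in $\{d\le2\ell\}$ and $h_2$ in $\{d\ge\ell\}$, where $\ell=L^{\kappa/9}$. Cauchy's estimate gives $|D\Psi(\phi)h_1|\le C_0L^\kappa\sup_{2B_{n-1}}|\Psi|$.

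If $d(\te')\le\ell/4$, then $d_n(\te',z)\ge Ld(z)/C_0$ near the support of $h_2$. Therefore $|h_2|_{n,\te',w}\le C_0L^{-1-w}$. Otherwise $|h_2|_{n,\te',w}\le C_0L^{-1}d(\te')^w\le C_0L^{-3}d(\te')^{400}$. So $|D\Psi(\phi)h_2|\le C_0L^{-1}\mathfrak a$.
\end{proof}

A deterministic functional is \emph{symmetric} if it commutes with spatial translations and with the $48$ isometries of the cube. It is \emph{flat at level $n$} if it vanishes to third order at $\phi=0$ when restricted to fields with spatial spectrum in $|k|\le\la_{n-1}/4$.

\begin{lemma}\label{sym}
Let $n'<n$ and $\Lambda=\la_n/\la_{n'}$. If $R$ is symmetric, then $[R]_{n'}\le C_0\|R\|'_{n,1}$. If $R$ is flat at level $n$, then $[R]_{n'}\le C\Lambda^{-\kappa}\|R\|'_{n,1}$.
\end{lemma}
\begin{proof}
Let $\phi\in2B_{n'}$, so that $|\phi|_n\le2/\Lambda$. By Lemma \ref{scale}, it suffices to bound $R(\phi)[\te']_n$ and multiply by $\Lambda^2$.

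Suppose $R$ is symmetric. Then $R(0)=0$, because an invariant symmetric traceless matrix vanishes. The isometry $x\mapsto-x$ shows that $DR(0)$ annihilates fields which are constant in space. For $\te'=(I',x')$ we may thus replace $\phi$ by $\phi-\phi(\cdot,x')$ in the linear term. Since $2\beta>1$, we have $|\phi-\phi(\cdot,x')|_{n,\te',1}\le C_0\Lambda^{-2}$. By Cauchy's estimate, the terms of higher order are at most $C_0\Lambda^{-2}\|R\|'_{n,1}$.

Suppose $R$ is flat. Let $\phi'$ be a smooth Fourier truncation of $\phi$ to $|k|\le\la_{n-1}/4$. Then $|\phi-\phi'|_n\le C\Lambda^{-1-2\beta}$ and $|R(\phi')[\te']_n|\le C\Lambda^{-3}\|R\|'_{n,1}$.
\end{proof}

\begin{lemma}\label{conc}
Let $\PP(G)\ge\frac12$. Let $\Psi$ be a random variable with $|\Psi(\xi+h)-\Psi(\xi)|\le\ell\|h\|_{L^2}$ whenever $\xi,\xi+h\in G$. Assume that $|\Psi|\le K$, or that $G=\Omega$, in which case we set $K=0$. Then, for $s\ge1$,
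\begin{gather*}
\PP\big(G,\ |\Psi-\E\Psi|>C_0(s\ell+K\PP(G^c))\big)\le C_0e^{-s^2},\\
\|\Psi-\E\Psi\|_{L^q}\le C_0\big(\ell+K\PP(G^c)^{1/q}\big).
\end{gather*}
\end{lemma}
\begin{proof}
We may take $\Psi$ real. Let $m$ be a median of $\Psi$ given $G$. The set $G\cap\{\Psi\le m\}$ has probability at least $\frac14$. By Borell's isoperimetric inequality \cite{Bo}, its enlargement by the Cameron-Martin ball of radius $s$ has probability at least $1-C_0e^{-s^2/4}$. On the intersection of this enlargement with $G$ we have $\Psi\le m+s\ell$. Argue in the same way for $-\Psi$ and integrate.
\end{proof}

\section{Estimates for Stochastic Convolutions and Their Reynolds Stress}\label{sec:noise}
\subsection{Decomposition of the noise}
Let $F^j$ be the part of $F$ in band $j$. Write $F^j=\sum_{m\ge j}F^j_m$, where $F^j_j$ contains the frequencies $|\tau|\le\la_j^2$, and $F_m^j$ contains $\la_{m-1}^2<|\tau|\le\la_m^2$ for $m>j$. Let $\mathring X^j_m$ be the stationary solution of $\partial_tX=\nu_m\Delta X+F^j_m$. Set
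\[
X^j_m=\mathring X^j_m\quad(m>j),\qquad X^j_j=\mathring X_j^j-e^{\nu_jt\Delta}\sum_{m\ge j}\mathring X^j_m(0).
\]
Put $X_m=\sum_{j\le m}X^j_m$ and $F_m=\sum_{j\le m}F^j_m$. Then $\partial_tX_m=\nu_m\Delta X_m+F_m$ and $\sum_mX_m(0)=0$. Different bands $j$ are independent.

\begin{lemma}\label{blocks}
For $p\ge2$,
\[
\mm^p_m(X^j_m)\lesssim\sqrt p\,g_j(\la_j/\la_m)^{3/2},\qquad\lip_m(X^j_m)\lesssim g_j(\la_j/\la_m)^{1/2-b}.
\]
\end{lemma}
\begin{proof}
On the spectrum of $F^j_m$ we have $|\nu_m|k|^2+i\tau|\asymp\la_m^2$. By \eqref{hpf}, the pointwise variance of $\mathring X^j_m$ is $\lesssim g_j^2\la_m^2(\la_j/\la_m)^{4-2b}$. Each space or time derivative costs a factor $\la_m$ or $\la_m^2$ in standard deviation. Sobolev embedding on $Q_m(z)$ gives the first bound.

Let $Y$ be the change of $\mathring X^j_m$ under a shift of norm one. Use $\dot H^{\alpha-1/2}(\R)\subset L^r(\R)$, Plancherel's theorem and $\alpha-\frac12\ge\frac b2$. This gives
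\[
\|Y\|_{L^2_xL^r_t}\lesssim\sup_{k,\tau}\frac{|\tau|^{\alpha-1/2}\sqrt{a(k)|k|f(\tau/|k|^2)}}{\la_m^2}\lesssim g_j\la_j^{1/2}(\la_m/\la_j)^b\la_m^{2\alpha-3},
\]
and likewise for derivatives. We have $W^{1,r}_t\subset C^\beta_t$ and $r\ge2$. So Sobolev's and Minkowski's inequalities bound $\|Y\|_{Z_m}$ by $\la_m^{5/2-2\alpha}$ times the right-hand side. This is the second bound.

In the correction to $X^j_j$, each Fourier coefficient of the initial value has variance $\lesssim g_j^2/\la_j$. Also, $e^{-\nu_j|k|^2|t|}$ has $\dot H^{\alpha-1/2}$ norm $\lesssim\la_j^{2\alpha-2}$. The same two bounds follow.
\end{proof}

We take $L^{1/2-b}\ge4$. Then
\begin{equation}\label{Xbound}
\mm^q_m(X_m^j)+\lip_m(X^j_m)\lesssim4^{-(m-j)}g_j,\qquad p^{-1/2}\mm^p_m(X_m)+\lip_m(X_m)\lesssim\bg_m.
\end{equation}

\subsection{The Reynolds stress of one band}
Let $v_0$ solve $\partial_tv_0=\nu_j\Delta v_0+F^j$. Let $\mathcal G_j\sigma$ be the solution of $\partial_t\psi=\nu_j\Delta\psi+(\chi_{j+1}-\chi_{j-2})\cD\sigma$. Both have zero initial data. For deterministic $\phi$ put $v_{l+1}=2\gamma_j\mathcal G_j(\phi\odot v_l)$ and
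\[
\cJ_j(\phi)=\gamma_j\,\E\big[2v_0\odot v_1+v_1\odot v_1+2v_0\odot v_2\big].
\]

\begin{lemma}\label{reynolds}
For $n<j$ and $\Lambda=\la_j/\la_n$,
\[
\big[\cJ_j-\hat\gamma_j\,\phi\odot\phi+\hat\nu_j\cS\phi\big]_n\lesssim g_j^2(\Lambda^{-\kappa}+g_j^2).
\]
\end{lemma}
\begin{proof}
\textit{First step: Localisation.} The linear and quadratic parts of $\cJ_j$ are integral operators. Their kernels are built from the rapidly decaying kernel of $\mathcal G_j$, of mass $\lesssim\la_j^{-1}$, and the covariance of $v_0$, which is $\lesssim g_j^2\la_j^2$. So their moments with respect to $d_j$ are $\lesssim g_j^2\la_j$ and $\lesssim g_j^2$, respectively.

Fix $\phi\in2B_n$ and $z=(t,x)$, and lift all fields to $\R^3$. By interpolation, $\nabla\phi$ is $\beta/2$-H\"older in time. Hence, for $z'=(t',x')$ and $d=d_j(z,z')$,
\begin{align*}
\phi(z')&=\phi(t',x)+\nabla\phi(z)(x'-x)+O(\la_n^2\la_j^{-1}\Lambda^{-\beta}d^2),\\
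\phi(z')&=\phi(z)+O(\la_n\Lambda^{-1}d).
\end{align*}
By parity, the linear part annihilates $\phi(t',x)$. Up to a pointwise error $O(g_j^2\la_n^2\Lambda^{-\beta})$, we may therefore evaluate the linear part on a linear field and the quadratic part on a constant field.

Next, replace $v_0$ by the stationary solution and extend the time integrals to $-\infty$. The error is $O(g_j^2\la_n^2e^{-c\la_j^2t})$. Tested at level $n$, it is $O(g_j^2\Lambda^{-2(1-\alpha)})$.

\textit{Second step: Constant fields.} Write $\gamma=\gamma_j$ and $\mu=\nu_j|k|^2$. For $\phi\equiv u$, the $v_l$ are the Taylor coefficients of the field whose mode $(k,\tau)$ is $\hat F/(\mu+i\tau+i\gamma u\cdot k)$. The quadratic term of $|\mu+i\tau+i\gamma u\cdot k|^{-2}\Pi(k)$ is
\[
\gamma^2|k|^2\frac{3\tau^2-\mu^2}{(\mu^2+\tau^2)^3}(u\cdot\hat k)^2\Pi(k).
\]
The spherical average of $(u\cdot\hat k)^2\Pi(k)$ has traceless part $-\frac2{15}u\odot u$. Multiply by $\gamma a(k)|k|f(\tau/|k|^2)$, integrate in $\tau$, and sum over the band. The result is $g_j^2\gamma^3\mathsf B(\nu_j)\,u\odot u$.

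\textit{Third step: Linear fields.} Let $\phi=Kx$. Multiples of the identity contribute nothing, by cubic symmetry, so assume $\operatorname{tr}K=0$. Then $v_0+v_1$ is the first-order expansion of the solution of
\[
\partial_tv+\gamma(\phi\cdot\nabla v+v\cdot\nabla\phi)+\nabla p=\nu_j\Delta v+F^j.
\]
Without force, this equation has the solutions $y(t)e^{ik(t)\cdot x}$, where
\[
\dot k=-\gamma K^Tk,\qquad\dot y=-\gamma My-\nu_j|k|^2y,\qquad M=(\mathrm{Id}-2\hat k\otimes\hat k)K.
\]
To first order, a mode created at time $t-s$ is multiplied at time $t$ by $e^{-\mu s}(1-\gamma sM+\gamma\mu s^2\,\hat k\cdot K\hat k)$. So the mode $(k,\tau)$ of the force contributes to $v$ at $x=0$ with the factor
\[
\frac1{\mu+i\tau}-\frac{\gamma M}{(\mu+i\tau)^2}+\frac{2\gamma\mu\,\hat k\cdot K\hat k}{(\mu+i\tau)^3}.
\]
Its first-order contribution to $\E[v\otimes v]$, after dropping terms odd in $\tau$, is
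\[
-\frac{\gamma\mu}{(\mu^2+\tau^2)^2}(M\Pi+\Pi M^T)+\frac{4\gamma\mu(\mu^2-\tau^2)}{(\mu^2+\tau^2)^3}(\hat k\cdot K\hat k)\Pi.
\]
The spherical averages of $M\Pi+\Pi M^T$ and $(\hat k\cdot K\hat k)\Pi$ are $\frac4{15}\cS\phi$ and $-\frac1{15}\cS\phi$. The total is $-\frac8{15}\gamma\mu^3(\mu^2+\tau^2)^{-3}\cS\phi$. Integrating and summing as before gives $-g_j^2\gamma^2\mathsf A(\nu_j)\cS\phi$.

In the last two steps we replaced lattice averages over dyadic shells by spherical averages, at a cost $O(g_j^2\la_j^{-1})$. Finally, $\hat\nu_j=g_j^2\gamma_j^2\mathsf A(\nu_j)+O(g_j^4)$, and similarly for $\hat\gamma_j$.
\end{proof}

\section{The effective stress}\label{sec:step}
\subsection{Elimination of one band}
Define the multiplier $\nu_n(D)=\nu+\sum_{m>n}\hat\nu_m\chi_{m-1}$. It equals $\nu_n$ on $|k|\le\la_n$ and $\nu_n-\hat\nu_{n+1}(1-\chi_n)$ on $|k|\le2\la_n$. Let $\Gamma_n\sigma$ be the solution of
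\[
\partial_t\psi=\nu_n(D)\Delta\psi+(\chi_n-\chi_{n-1})\cD\sigma,\qquad\psi(0)=0.
\]
Everything in this subsection also holds with a constant viscosity in place of $\nu_n(D)$. All objects depend on the viscosity in a Lipschitz way.

\begin{lemma}\label{prop}
We have $|\Gamma_n\sigma|_{n,z}\le C\sup_\te d_n(z,\te)^{-20}|\sigma[\te]_n|$ and $\|\Gamma_n\sigma\|_{Z_n}\le C\|\sigma\|_{Z_n}$. If $\sigma$ ranges over a random family and $q/2\le p\le q$, then
\[
\Big\|\sup_\sigma|\Gamma_n\sigma|_{n,z}\Big\|_{L^p}\le C\sup_\te d_n(z,\te)^{-20}\Big\|\sup_\sigma|\sigma[\te]_n|\Big\|_{L^p}.
\]
\end{lemma}
\begin{proof}
We have $\Gamma_n=\Gamma_nP_n$, and the symbol vanishes near $k=0$. So the kernel is smooth for $t\ge0$ and decays faster than any power of $d_n$. Integrate by parts in time on intervals of length $\la_n^{-2}$. This writes $\la_n^{-1-l}\nabla^l\psi(t,x)$, for $l\le3$, as an integral of $\sigma[\te]_n$ against a rapidly decaying measure of mass at most $C$.

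The same holds for its time increments divided by $(\la_n^2|t-t'|)^{\beta'}$, since $\omega_n(\ell)\le2(\la_n^2\ell)^{\beta'}$. The first two bounds follow. The third follows from Minkowski's inequality and fractional Sobolev embedding, because $p(\beta'-\beta)>1$.
\end{proof}

For a \emph{direction} $V=(Y,X)$, made of a functional and a field, we let $\mm$ and $\lip$ be the sums of the two corresponding quantities.

\begin{lemma}\label{step}
Let $w\in\{5,9\}$, $\|\cT\|_{n,w}\le4\delta$ and $|X|_n\le4\delta$. For $\phi\in\frac12B_n$, the equation
\begin{equation}\label{fixed}
\Phi=\phi+X+\Gamma_n\cT(\Phi)
\end{equation}
has a unique solution in $\frac34B_n$. The map $\cF_n(\cT,X)(\phi)=\cT(\Phi)$ is holomorphic in $(\cT,X,\phi)$ and has the following properties.
\begin{enumerate}
\item[(i)] $\|\cF_n(\cT,X)-\cT\|'_{n,w}\le C\delta^2$. If $\cT$ is symmetric, then $\cF_n(\cT,0)-\cT$ is flat at level $n$.
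\item[(ii)] For two such pairs,
\[
\|(\cF_n(\cT,X)-\cF_n(\cT',X'))(\phi)\|_{Z_n}\le2\sup_{\phi'\in B_n}\|(\cT-\cT')(\phi')\|_{Z_n}+\|X-X'\|_{Z_n}.
\]
The analogous bound holds for the derivative $D\cF_n[V]$ in $(\cT,X)$.
\item[(iii)] Let $1\le v\le w-2$ and $q/2\le p\le q$. At any, possibly random, pair $(\cT,X)$ as above, and for random directions,
\[
\mm'^{\,p}_{n,v}(D\cF_n[V])\le2\,\mm^p_{n,v}(V),\qquad
\mm'^{\,p/l}_{n,v-l}(D^l\cF_n[V_1,\dots,V_l])\lesssim\prod_i\mm^p_{n,v}(V_i),
\]
where $l\in\{2,3\}$ and $l\le v-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{prop}, $\Gamma_nD\cT(\Phi)$ has norm at most $C\delta$ for each norm $|\cdot|_{n,z,v}$ with $0\le v\le w$. Since $d_n^{-5}$ is summable over cells, $D\cT(\Phi)$ and $\Gamma_nD\cT(\Phi)$ also have norm at most $C\delta$ for $Z_n$. So \eqref{fixed} is a contraction and $|\Phi-\phi|_n\le C\delta$. Moreover $\mathcal I=(1-\Gamma_nD\cT(\Phi))^{-1}$ is within $C\delta$ of the identity in all these norms. Cauchy's estimate now gives the bound in (i).

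If $\cT$ is symmetric, its Taylor terms of degree at most two send fields with spectrum in $|k|\le\la_{n-1}/4$ to stresses with spectrum in $|k|\le\la_{n-1}/2$. These are annihilated by $\Gamma_n$. So for $X=0$ we have $\Phi-\phi=O(\phi^3)$ on such fields, which proves flatness.

For (ii), write $\cT(\Phi)-\cT'(\Phi')=(\cT-\cT')(\Phi')+(\cT(\Phi)-\cT(\Phi'))$. The $Z_n$ norm of the last term is at most
\[
C\delta\big(\|X-X'\|_{Z_n}+\|\cT(\Phi)-\cT'(\Phi')\|_{Z_n}\big),
\]
and we absorb it. The derivative is treated in the same way, using
\begin{equation}\label{deriv}
D\cF_n[(Y,X_1)](\phi)=Y(\Phi)+D\cT(\Phi)\,\mathcal I\,\big(X_1+\Gamma_nY(\Phi)\big).
\end{equation}

For (iii) we need two observations. First, suppose $\Psi$ is holomorphic on $B_n$ and $|D\Psi(\phi)h|\le|h|_{n,z,v}$. Then on $\frac34B_n$
\begin{equation}\label{legs}
|D^l\Psi(\phi)[h_1,\dots,h_l]|\le C\prod_i|h_i|_{n,z,v_i}\qquad\text{if }v_i\ge0,\ \sum_iv_i<v.
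\end{equation}
Indeed, cut each $h_i$ into smooth pieces on which $d_n(z,\cdot)$ is dyadic. In each term, use the hypothesis for the most distant piece, at distance $\ell$, and Cauchy's estimate for the others. This gives a factor $\ell^{\sum v_i-v}$, which is summable over all terms.

Second, for a direction $V=(Y,X_1)$ put
\[
\Theta(z)=|X_1|_{n,z}+\sup_{\phi\in B_n}\Big(|\Gamma_nY(\phi)|_{n,z}+\sup_{|h|_{n,z,v}\le1}|\Gamma_nDY(\phi)h|_{n,z}\Big).
\]
Lemma \ref{prop} gives $\|\Theta(z)\|_{L^p}\le C\mm^p_{n,v}(V)$. Since $d_n^{-p}$ is summable over cells, the same bound holds for $\Theta^*=\sup_zd_n(\te,z)^{-1}\Theta(z)$. Thus a direction enters the argument of a functional as a field of weight one and size $\Theta^*$.

The first term of \eqref{deriv}, together with its derivative in $\phi$, is bounded by $\frac32\|Y\|_{n,\te,v}$. By \eqref{legs} and $v+1<w$, the second is bounded by $C\delta\Theta^*$. This proves the first estimate.

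Differentiating \eqref{deriv} further, in the directions $V_i$ and in $\phi$ along $h$, gives a finite sum of nested expressions in which $h$ and each $V_i$ occur once. Give $h$ the weight $v-l$. The arguments of a derivative of $Y_i$ then have total weight at most $v-1$, and those of a derivative of $\cT$ at most $v$. So \eqref{legs} applies at every node. Each direction contributes a factor $\|Y_i\|_{n,\te,v}$ or $\Theta_i^*$, and H\"older's inequality concludes.
\end{proof}

\subsection{The noiseless functional}
Let $c'=(\nu',\gamma')$ be in the range of the $c_n$ and let $\|\phi\|_\infty<L\la_n$. Define $\cQ^{c'}_n(\phi)=\gamma'(\phi+\psi)\odot(\phi+\psi)$, where
\begin{equation}\label{tree}
\partial_t\psi=\nu'\Delta\psi+(1-\chi_n)\cD\,\cQ_n^{c'}(\phi),\qquad\psi(0)=0.
\end{equation}
Summing over dyadic frequencies, the kernel $K$ of this linear problem satisfies $\int|K|d_n^{20}\le C\la_n^{-1}$. For small $\rho$, \eqref{tree} is therefore a contraction in $L^\infty$. The functional $\cQ_n^{c'}$ is symmetric, causal and Lipschitz in $c'$. All its norms at levels $n$ and $n+1$ are at most $\delta^2$. These bounds hold on its whole domain, and they use only the uniform part of the norms of $\phi$ and $h$.

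By uniqueness, $\cQ^{c'}_n(\phi)=\gamma'\phi\odot\phi$ if the spectrum of $\phi$ lies in $|k|\le\la_n/4$. Also by uniqueness, $\cQ^{c'}_{n-1}=\cF_n(\cQ^{c'}_n,0)$ when $\cF_n$ is taken with viscosity $\nu'$. We write $\cQ_n=\cQ_n^{c_n}$.

\subsection{The exact flow}
Take $\bar n$ very large depending on $N$, and in particular at least $N$ levels above the last forced band. Let $X_{\rm top}=\sum_{m>\bar n}X_m$ and
\[
G_{\bar n}=\{\|X_{\rm top}\|_\infty\le1\},\qquad\cT_{\bar n}=\mathbf 1_{G_{\bar n}}\cQ_{\bar n}(\cdot+X_{\rm top}).
\]
For $n\le\bar n$ define
\begin{equation}\label{flow}
\begin{gathered}
G_{n-1}=G_n\cap\{\|\cT_n\|_{n,9}\le\delta,\ |X_n|_n\le\delta\},\\
\cT_{n-1}=\mathbf 1_{G_{n-1}}\big(\cF_n(\cT_n,X_n)+\hat\nu_n\cS\big).
\end{gathered}
\end{equation}
Put $\bT_n=\E\cT_n$ and $\tT_n=\cT_n-\bT_n$. The law of the noise and the norms in \eqref{flow} are invariant under translations and cubic isometries, so $\bT_n$ is symmetric. For large $N$, Lemma \ref{step} gives the crude bound
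\begin{equation}\label{crude}
\|\cT_{n-1}\|'_{n,9}\le2\delta.
\end{equation}

The effective equation at level $n$ is
\begin{equation}\label{En}
\partial_t\phi=\nu_n(D)\Delta\phi+\chi_n\cD\cT_n(\phi)+\sum_{m\le n}F_m,\qquad\phi(0)=u_0+\sum_{m\le n}X_m(0).
\end{equation}
For divergence-free $\phi$ we have $\cD\cS\phi=-\Delta\phi$. Hence the counterterm in \eqref{flow} exactly cancels $\nu_{n-1}(D)-\nu_n(D)=\hat\nu_n\chi_{n-1}$. Consequently, on $G_{n-1}$, if $\phi\in B_{n-1}$ solves \eqref{En} at level $n-1$, then
\[
\Phi=\phi+X_n+\Gamma_n\cT_n(\Phi)\in B_n
\]
solves it at level $n$. A solution $\phi$ at level $\bar n$ gives the continuous mild solution $U=\phi+X_{\rm top}+\psi$ of \eqref{NS}, with $\psi$ from \eqref{tree} at $\phi+X_{\rm top}$.

By Lemma \ref{blocks}, $\|X_{\rm top}\|_\infty\le C_{N,T,p}\la_{\bar n}^{-1/3}$ in every $L^p(\Omega)$. Only finitely many spatial modes are forced. So, for $m>\bar n$, the uniform part of the $Z_{\bar n}$ norm of a shift of $X_m$ is at most $C_N$ times its $Z_m$ norm. By \eqref{Xbound}, the sum over $m>\bar n$ is at most $C_N4^{-\bar n}$. Since $\bg_{\bar n}^2\ge2^{-\bar n}g^2$, we can choose $\bar n$ such that
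\begin{equation}\label{top}
\PP(G_{\bar n}^c)\le(2^{-\bar n}g^2)^q,\qquad\lip_{\bar n}(\cT_{\bar n};G_{\bar n})+\mm^q_{\bar n,7}(\cT_{\bar n}-\cQ_{\bar n})+[\bT_{\bar n}-\cQ_{\bar n}]_{\bar n}\le\bg_{\bar n}^2.
\end{equation}

\section{A Priori Estimates}\label{sec:apriori}
Throughout this section $N$ is large.

\subsection{Fluctuations}
\begin{proposition}\label{fluct}
Suppose $[\bT_m]_m\le2\delta^2$ for $n\le m\le\bar n$. Then $\|\bT_m\|_{m,9}\le2\delta$ for these $m$. Moreover, for $n-1\le m\le\bar n$,
\[
\PP(G_m^c)\le(2^{-m}g^2)^q\le\bg_m^{2q},\qquad\lip_m(\cT_m;G_m)+\mm^q_{m,7}(\tT_m)\lesssim\bg_m.
\]
\end{proposition}
\begin{proof}
We argue by downward induction, starting from \eqref{top}.

\textit{First step: Lipschitz constant.} Since $2\alpha<\frac32$, Lemma \ref{step}(ii) and \eqref{Zcontr} give, for large $L$,
\begin{equation}\label{liprec}
\lip_{n-1}(\cT_{n-1};G_{n-1})\le\tfrac18\lip_n(\cT_n;G_n)+\lip_n(X_n).
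\end{equation}
By \eqref{Xbound} and \eqref{gbar}, $\lip_m(\cT_m;G_m)\lesssim\bg_m$ for all $m$. By \eqref{Zcontr}, this bounds the Lipschitz constant of each $\cT_m(\phi)[\te]_m$ with $\phi\in2B_m$.

\textit{Second step: The good event.} For $n=\bar n$ we have $\|\cT_n\|_{n,9}\le\delta$ by construction. Let $n<\bar n$. If $|I|\le\la_{n+1}^{-40}$, Lemma \ref{scale} and \eqref{crude} give $\|\cT_n\|_{n,\te,9}\le C_0L^{-2}\delta$. For the other tests, Lemma \ref{net} gives
\[
\|\cT_n\|_{n,\te,9}\le C_0L^{-\kappa}\delta+C\Big(2\delta^2+\max_{\phi\in\mathcal N}|\tT_n(\phi)[\te]_n|\Big).
\]
This is at most $\delta$ if the maximum is at most $\delta^2$.

By \eqref{crude} and Bernstein's inequality, $\tT_n(\phi)[\te]_n$ changes by less than $\delta^2/2$ when $x$ and the endpoints of $I$ move by $c\la_n^{-200}$. So it suffices to control $C_T\la_n^{C_0}$ random variables. Lemma \ref{conc}, and \eqref{Xbound} for $X_n$, yield
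\[
\PP(G_n\setminus G_{n-1})\le C_T\la_n^{C_0}e^{-c/\bg_n^2}.
\]
By \eqref{gbar}, for small $\eta$ the right-hand side is at most $C_T2^{-qn}e^{-c/g^2}$. For large $N$ this is less than $\frac12(2^{-(n-1)}g^2)^q$, which proves the bound on $\PP(G_{n-1}^c)$. Together with \eqref{crude}, it also gives $\|\bT_n\|_{n,9}\le2\delta$.

\textit{Third step: Moments.} Let $V_n=(\tT_n,X_n)$. On $G_{n-1}$, integrate $D\cF_n[V_n]$ along the segment from $(\bT_n,0)$ to $(\cT_n,X_n)$. Lemma \ref{step}(iii) and centring give
\[
\mm'^{\,q}_{n,7}(\tT_{n-1})\le4\,\mm^q_{n,7}(V_n)+O(\bg_n^2).
\]
Now apply Lemma \ref{net}, Minkowski's inequality, and Lemma \ref{conc} at the points of $\mathcal N$. We obtain
\begin{equation}\label{momrec}
\mm^q_{n-1,7}(\tT_{n-1})\le\tfrac18\mm^q_{n,7}(V_n)+C\,\lip_{n-1}(\cT_{n-1};G_{n-1})+O(\bg_n^2),
\end{equation}
which closes the induction.
\end{proof}

The same argument applies to the linearised flow.

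\begin{lemma}\label{linear}
Let $\mathcal R_l$ be deterministic functionals with $\|\mathcal R_l\|_{l,5}\le4\delta$. Given a direction $V$ at level $m$, set $Y_{m-1}=D\cF_m(\mathcal R_m,0)[V]$ and $Y_{l-1}=D\cF_l(\mathcal R_l,0)[(Y_l,0)]$ for $l<m$. If $V$ is linear in the noise, then for $n<m$
\[
\mm^q_{n,3}(Y_n)\lesssim6^{-(m-n)}\big(\mm^q_{m,3}(V)+\lip_m(V)\big).
\]
If instead $m=n+M$ and $V=(\tT_m,0)$ satisfies the bounds of Proposition \ref{fluct}, then $\mm^q_{n,3}(Y_n)\lesssim2^{-M}\bg_n+C_M\bg_n^2$.
\end{lemma}
\begin{proof}
The $Y_l$ are centred. As above, Lemmas \ref{step}, \ref{net} and \ref{conc} give the recursions \eqref{liprec} and \eqref{momrec} for them, with weight $3$. In the first case the event is $\Omega$ and there is no error term. In the second case the event is $G_m$. The evaluations of $Y_l$ are then bounded by $C_M$, so the error term is $C_M\PP(G_m^c)^{1/q}\le C_M\bg_n^2$. Iterate the recursions and use $\bg_{n+M}\le2^{M/2}\bg_n$.
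\end{proof}

\subsection{The mean}
Set
\[
R_n=\bT_n-\cQ_n,\qquad\varepsilon_n=\max_{n\le m\le\bar n}\big(\|R_m\|_{m,5}+[R_m]_m\big).
\]

\begin{proposition}\label{mean}
We have $\varepsilon_{n_*}\to0$ as $N\to\infty$. In particular, the conclusions of Proposition \ref{fluct} hold down to level $n_*$.
\end{proposition}
\begin{proof}
Fix a large integer $M$. Here $o(1)$ denotes quantities which tend to zero as $N\to\infty$ for fixed $M$, uniformly in the levels. Implicit constants do not depend on $M$. Assuming $\varepsilon_{n'+1}\le\delta^2$, we shall prove
\begin{equation}\label{gronwall}
\varepsilon_{n'}\lesssim2^{-M}+o(1)+\sum_{n>n'}\bg_n^2\varepsilon_n.
\end{equation}
Since $\sum\bg_n^2\lesssim1$, Gr\"onwall's lemma then gives $\varepsilon_{n'}\lesssim2^{-M}+o(1)$. For large $M$ and $N$ this propagates the assumption, which holds initially by \eqref{top}. Letting $N\to\infty$ and then $M\to\infty$ proves the proposition. Under the assumption, Proposition \ref{fluct} is available for all $n>n'$.

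\textit{First step: Taylor expansion.} Define the symmetric functional
\[
E_n=\bT_{n-1}-\hat\nu_n\cS-\cF_n(\bT_n,0).
\]
Expand \eqref{flow} around $(\bT_n,0)$ in the centred direction $V_n=(\tT_n,X_n)$. Use Lemma \ref{step}(iii) with $w=9$ and $v=7$, and treat $G_{n-1}^c$ by H\"older's inequality. We get $\|E_n\|'_{n,5}\lesssim\bg_n^2$ and
\begin{align}
E_n&=\tfrac12\E\,D^2\cF_n(\bT_n,0)[V_n,V_n]+O(\bg_n^3)&&\text{in }\|\cdot\|'_{n,1},\label{T2}\\
\tT_{n-1}&=D\cF_n(\bT_n,0)[V_n]+O(\bg_n^2)&&\text{in }\mm^{q/2}_{n-1,3}.\label{T1}
\end{align}

\textit{Second step: Gaussian approximation.} Let $V^j_n=(Y^j_n,X^j_n)$, where $Y^j_{\bar n}=0$, $Y^j_{n-1}=D\cF_n(\cQ_n,0)[V^j_n]$, and $X^j_n=0$ for $n<j$. By Lemma \ref{linear} and \eqref{Xbound},
\[
\mm^q_{n,3}(V_n^j)\lesssim4^{-|n-j|}g_j.
\]

Iterate \eqref{T1} $M$ times, or until level $\bar n$, where \eqref{top} applies. Up to $C_M\bg_n^2$, this writes $\tT_n$ as the sum of the linear responses to $\tT_{n+M}$ and to $X_{n+1},\dots,X_{n+M}$. The backgrounds are $\mathcal R_m=\bT_m$. By Lemma \ref{linear}, the response to $\tT_{n+M}$ is $O(2^{-M}\bg_n+C_M\bg_n^2)$.

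Consider now the backgrounds $\mathcal R_m=\cQ_m+\zeta R_m$ with $|\zeta|\le\delta/\varepsilon_n$. The response to the $X_m$ is holomorphic in $\zeta$. By Lemma \ref{linear} it is $O(\bg_n)$, uniformly in $M$. By Cauchy's estimate, its values at $\zeta=1$ and $\zeta=0$ differ by $O(\varepsilon_n\bg_n)$. Adding the response to the $X_m$ with $m>n+M$ costs $O(2^{-M}\bg_n)$. Hence
\[
\mm^{q/2}_{n,3}\Big(V_n-\sum_jV^j_n\Big)\lesssim(\varepsilon_n+2^{-M}+o(1))\,\bg_n.
\]

Insert this in \eqref{T2}, using Lemma \ref{step}(iii) with $w=5$ and $v=3$. Replace $\bT_n$ by $\cQ_n$, again by Cauchy's estimate. Different bands are independent and centred, so in $\|\cdot\|'_{n,1}$
\begin{equation}\label{EB}
E_n=\sum_j\cB^j_n+O\big((\varepsilon_n+2^{-M}+o(1))\bg_n^2\big),\qquad\cB^j_n=\tfrac12\E\,D^2\cF_n(\cQ_n,0)[V^j_n,V^j_n].
\end{equation}
The $\cB^j_n$ are symmetric and $\|\cB^j_n\|'_{n,1}\lesssim16^{-|n-j|}g_j^2$.

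\textit{Third step: Summation.} We sum \eqref{EB} over $n>n'$ in the norm $[\cdot]_{n'}$. By Lemma \ref{sym}, symmetric errors simply add up. The terms with $|n-j|>M$ contribute $O(2^{-M})$. The bands $j\le n'+M+1$ contribute $O(Mg^2)=o(1)$.

Fix $j>n'+M+1$ and consider $\sum_{|n-j|\le M}\cB^j_n$. Remove the frequencies $|\tau|>\la_{j+M}^2$ from $F^j$. By \eqref{Xbound} and Lemma \ref{linear}, this costs $O(2^{-M}g_j^2)$. Then freeze all viscosities and coefficients at $c_j$. This costs $o(1)g_j^2$, since at most $2M+1$ steps are involved. After these changes, $v_0^M=\sum_{m=j}^{j+M}X^j_m$ is the field $v_0$ of Lemma \ref{reynolds} for the truncated force.

Starting from $\cQ^{c_j}_{j+M}$, apply the steps $\cF_m(\cdot,\zeta X^j_m)$, with $\zeta$ small. By uniqueness, the functional at level $n$ is $\cQ^{c_j}_n(\phi+\zeta\sum_{m>n}X^j_m)$. Let $\cA_n$ be the expectation of its coefficient of $\zeta^2$. It is symmetric, and its norms are at most $C_Mg_j^2$. The chain rule gives
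\[
\cA_{n-1}=D\cF_n(\cQ_n^{c_j},0)[(\cA_n,0)]+\cB^j_n,\qquad\cA_{j+M}=0.
\]
Differentiating Lemma \ref{step}(i) shows that the first term differs from $\cA_n$ by a flat functional. So $\sum_{|n-j|\le M}\cB_n^j$ equals $\cA:=\cA_{j-M-1}$, up to functionals of size $C_Mg_j^2$ which are flat at levels between $j-M$ and $j+M$.

We now compute $\cA(\phi)$ for $\phi$ with spectrum in $|k|\le\la_{j-M-1}/4$. Let $\mathcal G$ be the solution operator of the linear problem in \eqref{tree} at level $j-M-1$. The full field is $\phi+\zeta v+\zeta^2v'+\dots$, where
\[
v=v_0^M+2\gamma_j\mathcal G(\phi\odot v),\qquad\E v'=\mathcal G\cA(\phi),\qquad\cA(\phi)=\gamma_j\big(2\phi\odot\E v'+\E[v\odot v]\big).
\]
Since $\cA$ is symmetric, $\mathcal G\cA(\phi)=O(\phi^3)$, as in the proof of Lemma \ref{step}(i). In the terms of $v$ of degree one and two in $\phi$, the operator $\mathcal G$ acts only on frequencies where it coincides with $\mathcal G_j$.

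Let $\cJ_j^M$ be $\cJ_j$ built from $v_0^M$. We have shown that $\cA-\cJ_j^M$ is flat at level $j-M$. Furthermore, $\cJ^M_j-\cJ_j$ is symmetric and is $O(2^{-M}g_j^2)$ in $\|\cdot\|'_{j,1}$. This follows from the kernel bounds in the proof of Lemma \ref{reynolds} and the variance bound in the proof of Lemma \ref{blocks}.

By Lemma \ref{sym}, all flat terms together contribute at most $C_M\sum_jg_j^2(\la_{n'}/\la_{j-M})^\kappa=o(1)$. Set
\[
E_n'=E_n+\hat\nu_n\cS-\hat\gamma_n\,\phi\odot\phi.
\]
Lemma \ref{reynolds} now gives
\begin{equation}\label{sumE}
\Big[\sum_{n>n'}E'_n\Big]_{n'}\lesssim2^{-M}+o(1)+\sum_{n>n'}\bg_n^2\varepsilon_n.
\end{equation}

\textit{Fourth step: Conclusion.} We have $R_{n-1}=R_n+I_n+E_n'$, where
\[
I_n=\big(\cF_n(\bT_n,0)-\bT_n\big)-\big(\cQ_{n-1}-\cQ_n-\hat\gamma_n\,\phi\odot\phi\big)
\]
is flat at level $n$. By Lemma \ref{step}(i) and Cauchy's estimate, $\cT\mapsto\cF_n(\cT,0)-\cT$ has Lipschitz constant $C\delta$ on the ball of radius $2\delta$. Also $\cQ_{n-1}=\cF_n(\cQ_n,0)+O(\bg_n^2)$. Hence $\|I_n\|'_{n,5}\le C\delta\varepsilon_n+O(\bg_n^2)$.

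Let $\mathcal E$ be the right-hand side of \eqref{sumE}. Summing over $n>n'$, and using Lemma \ref{sym} and \eqref{top}, we obtain
\[
[R_{n'}]_{n'}\le C\delta\,\varepsilon_{n'+1}+O(\mathcal E).
\]
Since $\|R_{n'}\|'_{n'+1,5}\le2\varepsilon_{n'+1}+o(1)$, Lemma \ref{net} gives
\[
\|R_{n'}\|_{n',5}+[R_{n'}]_{n'}\le(C_0L^{-\kappa}+C\delta)\,\varepsilon_{n'+1}+O(\mathcal E)\le\tfrac12\varepsilon_{n'+1}+O(\mathcal E).
\]
As $\mathcal E$ increases when $n'$ decreases, \eqref{gronwall} follows by induction.
\end{proof}

\section{Passage to the limit}\label{sec:limit}
\begin{proof}[Proof of Theorem \ref{main}]
We remain in the rescaled variables and write $n=n_*$, $c_*=(\nu_*,\gamma_*)$. Let $\phi_*$ solve
\[
\partial_t\phi_*=\nu_*\Delta\phi_*+\gamma_*\chi_n\cD(u\odot u),\qquad\phi_*(0)=u_0.
\]
Since $u$ is smooth, $\phi_*$ is bounded in $C^1_tC^2_x$ uniformly in $n$, and $\phi_*\to u$ uniformly as $n\to\infty$. Take $n$ so large that $\phi_*\in\frac14B_n$. The difference $u-\phi_*$ solves \eqref{tree}, so $\cQ^{c_*}_n(\phi_*)=\gamma_*u\odot u$. Thus $\phi_*$ is a fixed point of
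\[
\Psi(\phi)(t)=e^{\nu_*t\Delta}u_0+\int_0^te^{\nu_*(t-t')\Delta}\chi_n\cD\cQ_n^{c_*}(\phi)(t')\,dt'.
\]
By causality, $D\Psi(\phi_*)$ is a Volterra operator on $L^\infty$. It also maps $L^\infty$ boundedly into the space with norm $|\cdot|_n$. So $1-D\Psi(\phi_*)$ is invertible on that space.

Write \eqref{En} in mild form as $\phi=\Psi_N(\phi)$, and let $N\to\infty$ with $n$ fixed. Then $c_n\to c_*$, and the symbol of $\nu_n(D)$ converges boundedly to $\nu_*$. The terms $F_m$ and $X_m(0)$ with $m\le n$ tend to zero. Propositions \ref{fluct} and \ref{mean} give $\PP(G_n)\to1$ and $\mm^q_{n,5}(\cT_n-\cQ_n^{c_*})\to0$. The argument of Lemma \ref{prop}, now for finitely many Fourier modes and cells, shows that
\[
\sup_{\phi\in B_n}|\Psi_N(\phi)-\Psi(\phi)|_n\to0\qquad\text{in probability}.
\]
By Cauchy's estimate, the derivatives also converge on $\frac12B_n$. Hence, with probability tending to one, the map
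\[
\phi\mapsto\phi+(1-D\Psi(\phi_*))^{-1}(\Psi_N(\phi)-\phi)
\]
is a contraction on a small ball of real fields around $\phi_*$. Its fixed point $\phi_N$ solves \eqref{En}, and $\phi_N\to\phi_*$ in probability.

On $G_n$, the reconstruction described after \eqref{En} gives a continuous mild solution of \eqref{NS},
\[
U^N=\phi_N+\sum_{m>n}X_m+\sum_{n<m\le\bar n+1}\psi_m.
\]
Here $\|\psi_m\|_\infty\lesssim\la_m$, and $\psi_m$ has spectrum in $|k|\ge\la_{m-1}$. Uniqueness and spatial smoothness of bounded mild solutions are classical, since the force has finitely many spatial modes.

For $s>1$, the last sum is $O(\la_n^{1-s})$ in $C([0,T];H^{-s})$. By Lemma \ref{blocks} and a union bound over cells, the expected norm of the first sum is at most
\[
C_T\sum_{j\le m}g\,\la_j^{1-s}(\la_j/\la_m)^{1/2}\sqrt{m+1}\le C_{T,s}\,g\to0.
\]
Let $N\to\infty$ and then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{memory}]
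Since $\mathsf A>0$, the viscosity increases along \eqref{ode}, and
\begin{equation}\label{slope}
\frac{d\log\gamma}{d\log\nu}=\frac{\nu\mathsf B(\nu)}{\mathsf A(\nu)}=\frac14-\frac{3\langle s^2\rangle_\nu}{4\nu^2}<\frac14.
\end{equation}
Here $\langle\cdot\rangle_\nu$ is the average with weight $f(s)(\nu^2+s^2)^{-3}$. So $\gamma$ is a positive function of $\nu$ which grows at most like $\nu^{1/4}$. Since $\mathsf A(\nu)=O(\nu^{b-2})$ at infinity, the solution is global. Its viscosity tends to infinity, because $\dot\nu$ is a positive continuous function of $\nu$.

(i) We have $\int f_H(s)(\nu^2+s^2)^{-1}ds=\frac12\Gamma(2H+1)\nu^{-2H}$. Differentiating in $\nu$ gives
\[
\mathsf A=\tfrac2{15}H(1+H)\Gamma(2H+1)\nu^{-1-2H},\qquad\mathsf B=\tfrac1{15}H(2H-1)\Gamma(2H+1)\nu^{-2-2H}.
\]
The slope \eqref{slope} is the constant $\frac{2H-1}{2(1+H)}$, and the equation for $\nu$ separates.

(ii) Let $\mathsf P(\nu)=\int\nu f(s)(\nu^2+s^2)^{-1}ds$. Then $\mathsf B=\mathsf P''/(15\nu)$. If $f$ is constant, so is $\mathsf P$, and $\gamma_*=1$.

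In general, $\gamma_*$ is real analytic in $\Sigma$. If it equals one on a set which is not discrete, it equals one identically. Then $\mathsf P''=0$, and $\mathsf P(\nu)=O(\nu^b)$ forces $\mathsf P$ to be a constant $\pi f_0$. Thus $\int(f(s)-f_0)(\nu^2+s^2)^{-1}ds=0$ for all $\nu>0$. As $f$ is even, injectivity of the Stieltjes transform gives $f=f_0$ almost everywhere.

(iii) The inequalities are necessary by \eqref{slope}. Conversely, fix $\nu_*>\nu$ and take $f=\mathbf 1_{\{\tau\le|s|\le2\tau\}}$. Choose $\Sigma$ so that the viscosity reaches $\nu_*$. Integrating \eqref{slope} shows that $\gamma_*$ is continuous in $\tau$. It tends to $(\nu_*/\nu)^{1/4}$ as $\tau\to0$ and to zero as $\tau\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{euler}]
Let $y=\gamma^{2(1+H)/(2H-1)}>1$. By Theorem \ref{memory}(i), for each $\nu$ there is $\Sigma$ with $(\nu_*,\gamma_*)=(y\nu,\gamma)$. Choose amplitudes satisfying \eqref{hpa} and supported in $|k|\ge N$.

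After the time change $t\mapsto\gamma t$, equation \eqref{limit} is the Navier-Stokes equation with viscosity $y\nu/\gamma$. The classical inviscid limit on the torus (see \cite{Ma}) states that, for small viscosity, its solution is smooth on $[0,\gamma T]$ and converges to $u^E$ in $C([0,\gamma T];L^2)$. Apply Theorem \ref{main} for each small $\nu$, and then let $\nu\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AV} S. Armstrong, V. Vicol, Anomalous diffusion by fractal homogenization, \emph{Ann. PDE} 11 (2025).
\bibitem{Bo} C. Borell, The Brunn-Minkowski inequality in Gauss space, \emph{Invent. Math.} 30 (1975).
\bibitem{CGT} G. Cannizzaro, M. Gubinelli, F. Toninelli, Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$, \emph{Comm. Math. Phys.} 405 (2024).
\bibitem{DH1} A. Debussche, M. Hofmanov\'a, Rough analysis of two scale systems, preprint (2023).
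\bibitem{DH2} A. Debussche, M. Hofmanov\'a, Fluctuation dynamics in randomly advected Navier-Stokes equations below critical scaling, arXiv:2607.16132.
\bibitem{DHM} A. Debussche, B. Hug, E. M\'emin, From random advection to transport noise and the LU framework for the Navier-Stokes equations, arXiv:2611.05050.
\bibitem{DP} A. Debussche, U. Pappalettera, Second order perturbation theory of two-scale systems in fluid dynamics, \emph{J. Eur. Math. Soc.} (2024).
\bibitem{DS} Y. Deng, H. Shen, The four-dimensional Anderson model: a case study for critical SPDEs, arXiv:2607.10105.
\bibitem{DF} B. Dubrulle, U. Frisch, Eddy viscosity of parity-invariant flow, \emph{Phys. Rev. A} 43 (1991).
\bibitem{Du} P. Duch, Flow equation approach to singular stochastic PDEs, \emph{Probab. Math. Phys.} 6 (2025).
\bibitem{FP} F. Flandoli, U. Pappalettera, From additive to transport noise in 2D fluid dynamics, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 10 (2022).
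\bibitem{FNS} D. Forster, D. R. Nelson, M. J. Stephen, Large-distance and long-time properties of a randomly stirred fluid, \emph{Phys. Rev. A} 16 (1977).
\bibitem{FSS} U. Frisch, Z. S. She, P. L. Sulem, Large-scale flow driven by the anisotropic kinetic alpha effect, \emph{Physica D} 28 (1987).
\bibitem{GR} S. Gabriel, T. Rosati, Fluctuations in the weakly coupled 4D Anderson Hamiltonian, arXiv:2602.22509.
\bibitem{GVF} S. Gama, M. Vergassola, U. Frisch, Negative eddy viscosity in isotropically forced two-dimensional flow: linear and nonlinear dynamics, \emph{J. Fluid Mech.} 260 (1994).
\bibitem{KRYZ} S. Kotitsas, M. Romito, Z. Yang, X. Zhu, Gaussian fluctuations for the stochastic Landau-Lifshitz Navier-Stokes equation in dimension $D\ge2$, arXiv:2512.04567.
\bibitem{Ku} A. Kupiainen, Renormalization group and stochastic PDEs, \emph{Ann. Henri Poincar\'e} 17 (2016).
\bibitem{LS} X.-M. Li, S. Sobczak, Navier-Stokes with a fractional transport noise as a limit of multi-scale dynamics, arXiv:2601.21762.
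\bibitem{LOTT} P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, A diagram-free approach to the stochastic estimates in regularity structures, \emph{Invent. Math.} 237 (2024).
\bibitem{LT} E. Luongo, F. Triggiano, Averaging dynamics and Wong-Zakai approximations for a fast-slow Navier-Stokes system driven by fractional Brownian motion, arXiv:2602.08680.
\bibitem{Ma} N. Masmoudi, Remarks about the inviscid limit of the Navier-Stokes system, \emph{Comm. Math. Phys.} 270 (2007).
\bibitem{MHKZ} E. Medina, T. Hwa, M. Kardar, Y.-C. Zhang, Burgers equation with correlated noise: renormalization-group analysis and applications to directed polymers and interface growth, \emph{Phys. Rev. A} 39 (1989).
\bibitem{YO} V. Yakhot, S. A. Orszag, Renormalization group analysis of turbulence. I. Basic theory, \emph{J. Sci. Comput.} 1 (1986).
\end{thebibliography}
\end{document}
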